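\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bj}{\mathbf j}
\newcommand{\bx}{\bar x}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\title{Point charges in a Bopp--Land\'e--Thomas--Podolsky field:\\
global dynamics and convergence to the Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ relativistic point charges coupled to the
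Bopp--Land\'e--Thomas--Podolsky field, a Lorentz covariant modification of
Maxwell's theory at a small length $1/\kappa$. We prove that solutions exist for
all times and that, for fixed $\kappa$, they obey a Vlasov equation as
$N\to\infty$. We then derive the relativistic Vlasov--Maxwell system, with
propagation of chaos and on any time interval where its solution is regular, when
$\kappa\to\infty$ with $\kappa\le N^\delta$, $\delta<1/6$. This carries out the
derivation proposed by Elskens and Kiessling.
\end{abstract}

{\small
\noindent{\bf Keywords.} Vlasov--Maxwell system. Mean--field limit. Retarded interactions.

\noindent{\bf Math.~Subject Classification.} 35Q83, 82C22, 78A35, 82D10.}

\section{Introduction}

In \cite{EK}, Y.~Elskens and M.~Kiessling proposed to base the kinetic theory of
relativistic plasmas on a Lorentz covariant dynamics of point charges. Maxwell's
equations cannot serve this purpose as they stand, because the field of a point
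charge is infinite where the force has to be evaluated. They are replaced by the
equations of Bopp, Land\'e--Thomas and Podolsky (BLTP) \cite{Bopp,LT,Pod}. With
the speed of light equal to $1$ and $\Box=\partial_t^2-\Delta_x$, these read, in
the Lorenz gauge,
\begin{equation}\label{bltp}
(1+\kappa^{-2}\Box)\,\Box(\phi,A)=(\rho,\bj),\qquad
F=(E,B)=(-\nabla\phi-\partial_tA,\ \curl A).
\end{equation}
A unit charge at rest creates the potential $(1-e^{-\kappa|x|})/(4\pi|x|)$, and
Maxwell's theory corresponds to $\kappa=\infty$.

Let $\mathcal S$ be a finite set of species, with charges $e_\alpha\in\R$ and
masses $m_\alpha>0$. For a momentum per unit mass $u\in\R^3$ we set
\[
\gamma(u)=\sqrt{1+|u|^2},\qquad v(u)=\frac{u}{\gamma(u)},\qquad
\Lambda_\alpha(u)F=\frac{e_\alpha}{m_\alpha}\big(E+v(u)\times B\big).
\]
Denote by $\cF[q]$ the retarded solution of \eqref{bltp} for a unit charge moving
along $t\mapsto q(t)$. In the mean--field scaling, $N$ particles of species
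$\alpha_1,\dots,\alpha_N$ obey
\begin{equation}\label{part}
\left\{\begin{array}{l}
\dot X_i=v(U_i),\qquad \dot U_i=\Lambda_{\alpha_i}(U_i)\,F^N(t,X_i),\\[.2cm]
F^N=F_0+\displaystyle\frac1N\sum_{j=1}^Ne_{\alpha_j}\cF[X_j],
\end{array}\right.
\end{equation}
where $F_0$ is a given source--free field. The term $j=i$ is kept: it is the
self--force, which is finite in this theory \cite{LT,Zay,GPT}. The claim of
\cite{EK} is that, for large $N$ and $\kappa$, and if the dynamics lasts long
enough, such particles are described by the relativistic Vlasov--Maxwell system
\begin{equation}\label{vm}
\left\{\begin{array}{l}
\partial_tf_\alpha+v(u)\cdot\nabla_xf_\alpha+\Lambda_\alpha(u)F\cdot\nabla_uf_\alpha=0,\\[.15cm]
\partial_tE-\curl B=-\bj,\quad \partial_tB+\curl E=0,\quad \dive E=\rho,\quad\dive B=0,\\[.15cm]
(\rho,\bj)=\sum_\alpha e_\alpha\int(1,v(u))f_\alpha\ud u .
\end{array}\right.
\end{equation}
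The argument of \cite{EK} is presented as a road map, and its rigorous
justification is left open. It requires a dynamics which is global in time, a
mean--field limit, and the removal of the length $1/\kappa$.
\medskip

Mean--field limits for Lipschitz forces go back to \cite{BH,Dob}; for singular
instantaneous forces see \cite{HJ,LP}. For forces carried by waves, the
derivations we know of concern rigid extended particles, which are not Lorentz
covariant. A fixed form factor is treated in \cite{EKR} for a scalar field and in
\cite{Gol} for the Maxwell field, and it leads to regularized kinetic equations.
The closest result to ours is due to Lazarovici \cite{Laz}, who obtains \eqref{vm}
from rigid charges of radius $N^{-\delta}$, $\delta<1/12$. For BLTP point charges,
the force law is derived from conservation of momentum in \cite{Kie,HR}. Local
well--posedness, due to Kiessling and Tahvildar-Zadeh, is reported in \cite{Kie},
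and global results for one particle are given in \cite{HRH}.
\medskip

We settle the three points above. System \eqref{part} has global solutions for all
initial states; in particular no charge reaches the speed of light. At fixed
$\kappa$ the mean--field limit holds for all times. Finally, \eqref{vm} is obtained
when $N,\kappa\to\infty$ with $\kappa\le N^\delta$, $\delta<1/6$. As far as we
know, this is the first derivation of \eqref{vm} from a Lorentz covariant particle
dynamics.

Our starting point is the strategy of De Bi\`evre, Goudon and Vavasseur \cite{DGV}
for particles coupled to vibrating membranes. They solve the wave equation, so that
the force becomes a free part plus a memory operator acting on the particles alone.
They apply Dobrushin's method to this closed equation, and they recover a classical
Vlasov system when the memory kernel concentrates. In \cite{DGV} the kernel is an
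integral over a variable transverse to the physical space. The same is true here:
$\cF[q]$ is an integral of Li\'enard--Wiechert expressions over a fourth space
coordinate, with a Bessel function as form factor.

The new difficulty is that this form factor is not integrable. Estimates in the
supremum norm therefore lose a power of $\kappa$, which Gr\"onwall's lemma would
exponentiate. We first close an estimate in mean square, where nothing is lost,
and then insert it as a source term in the estimate of the largest deviation. The
first step uses ideas of Loeper \cite{Loe} and \cite{Laz}, together with the
non--resonance of slow particles and waves \cite{GS,BGP}. The second uses the
logarithmically weighted distance of Lazarovici and Pickl \cite{LP}.

Some limitations should be stated. We do not prove uniqueness for \eqref{part}
after a collision; our estimates hold for every solution. The length $1/\kappa$
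remains much larger than the distance between particles. The radiation--reaction
corrections to \eqref{vm}, also discussed in \cite{EK}, are not considered.
\medskip

In Section~\ref{s:prel} we eliminate the field and estimate the resulting kernel.
Section~\ref{s:ex} deals with fixed $\kappa$ (Theorems~\ref{t:part}
and~\ref{t:mf}). Section~\ref{s:as} contains the derivation of \eqref{vm}
(Theorem~\ref{t:main}).

\section{Preliminary discussion: elimination of the field}\label{s:prel}

We fix an arbitrary $0<T<\infty$. The phase space
$\mathcal Z=\R^3\times\R^3\times\mathcal S$, with points $z=(x,u,\alpha)$, carries
the distance $|x-x'|+|u-u'|+\mathbf 1_{\alpha\ne\alpha'}$, and $W_1$ is the
associated Kantorovich distance. Our assumptions on the data are
\begin{equation}\tag{\bf H1}\label{H1}
F_0\text{ is bounded and Lipschitz on }[0,T]\times\R^3,
\end{equation}
\begin{equation}\tag{\bf H2}\label{H2}
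f_0\text{ is a bounded, compactly supported probability density on }\mathcal Z.
\end{equation}
Trajectories are extended to $t<0$ by uniform motion, and densities by free
streaming. Thus, as in \cite{Kie}, the initial field is a source--free field plus
the fields co--moving with the charges. A \emph{world line} is a $C^1$ map
$q:(-\infty,T]\to\R^3$, affine on $(-\infty,0]$, with $\dot q$ Lipschitz and
$\sup|\dot q|<1$.

The retarded fundamental solution of \eqref{bltp} is the difference of those of
$\Box$ and $\Box+\kappa^2$. Their singular parts cancel, which leaves
\[
G_\kappa(t,x)=\frac{\kappa J_1(\kappa\sqrt{t^2-|x|^2})}{4\pi\sqrt{t^2-|x|^2}}\
\mathbf 1_{t>|x|}.
\]
We shall use the following properties of the Bessel functions: $|J_0|\le J_0(0)=1$,
$J_0'=-J_1$, $(J_1(y)/y)'=-J_2(y)/y$, $J_1(y)/y\to1/2$ as $y\to0$, and
$|J_k(y)|\le C\min(y^k,y^{-1/2})$.

Let us introduce a transverse variable $y\ge0$, write $\bx=(x,y)\in\R^4$, and
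identify $\R^3$ with $\{y=0\}$. Given a world line $q$, the contraction principle
defines a unique retarded time $s=s_q(t,\bx)\le t$ by
\[
t-s=|\bx-q(s)|.\qquad\text{We set}\quad \tau=t-s,\qquad
n=\frac{\bx-q(s)}{\tau}\in\mathbb S^3 .
\]
With $n'$ the projection of $n$ on $\R^3$, let
\[
h[q](t,x,y)=\mathsf H(n',\dot q(s)),\qquad
\mathsf H(n',v)=\frac{(n'-v,\ v\times n')}{1-n'\cdot v}.
\]
The potentials of the charge are $\int G_\kappa(t-s,x-q(s))(1,\dot q(s))\ud s$.
They are locally Lipschitz. We differentiate them and take
$y=((t-s)^2-|x-q(s)|^2)^{1/2}$ as integration variable, so that
$y\ud y=-\tau(1-n'\cdot\dot q)\ud s$. This gives
\begin{equation}\label{field}
\cF[q](t,x)=\frac{\kappa^2}{4\pi}\left(\frac12\,h[q](t,x,0)
-\int_0^\infty\frac{J_2(\kappa y)}{y}\,h[q](t,x,y)\ud y\right),
\end{equation}
where the first term comes from the end point of the integral; compare \cite{GPT}.
The measure $\frac12\delta_0-J_2(\kappa y)\ud y/y$ has a finite total mass in
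absolute value, independent of $\kappa$. We denote by $\nu$ its absolute value,
normalized to be a probability measure.

Only the first term of \eqref{field} is ambiguous, and only at $x=q(t)$. There, we
call \emph{admissible} any value of $h[q](t,x,0)$ in $\mathcal C(\dot q(t))$, where
\[
\mathcal C(v)=\{\mathsf H(n',v):|n'|\le1\}.
\]
This set is compact and convex, being a linear--fractional image of a ball, and it
contains $0$. Unless otherwise stated we use the value $0$. It is the average over
directions in the rest frame of the charge, and it gives the self--force of
\cite{LT,Zay,GPT}.

If a density $f$ is obtained by transporting $f_0$ along world lines $Y_z$, the
retarded field of its charge and current is
\begin{equation}\label{Lop}
\cL_\kappa(f)=\int_{\mathcal Z}e_\alpha\,\cF[Y_z]\,f_0(z)\ud z .
\end{equation}
The kinetic counterpart of \eqref{part} is thus the closed equation
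\begin{equation}\label{kin}
\partial_tf_\alpha+v(u)\cdot\nabla_xf_\alpha+\Lambda_\alpha(u)F\cdot\nabla_uf_\alpha=0,
\qquad F=F_0+\cL_\kappa(f),\qquad f(0)=f_0 .
\end{equation}

We now compare two world lines $X,Y$ such that $|\dot X|,|\dot Y|\le\bar v<1$ and
$|\ddot Y|\le\bar a$. No bound on $\ddot X$ will be used. For $0\le t\le T$ we set
\[
b=\sup_{[0,t]}|X-Y|,\qquad d=\sup_{[0,t]}\big(|X-Y|+|\dot X-\dot Y|\big),\qquad
a(s)=|\ddot X(s)-\ddot Y(s)| .
\]
We call $X$ a \emph{perturbation} of $Y$ if moreover $X=Y$ on $(-\infty,0]$ and
$\ddot Y$ is $\bar a$--Lipschitz on $(0,T]$. The symbol $K_k=K_k[q](t,\bx)$ stands
for any expression $\tau^{-k}P(n,\dot q(s))$, where $P$ is a smooth function on
$\mathbb S^3\times\{|v|<1\}$ which depends neither on $q$ nor on $\kappa$. In this
section the constants depend only on $T,\bar v,\bar a$ and on these functions $P$.

\begin{lemma}[Estimates on retarded quantities]\label{l:ret}
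Let $r=|\bx-Y(t)|>0$.
\begin{itemize}
\item[i)] For $q=Y$ we have $(1-\bar v)\tau\le r\le2\tau$. Away from any world line
$q$, the function $K_k[q]$ is locally Lipschitz and, almost everywhere,
\[
\nabla_{t,\bx}K_k=K_{k+1}+K_k\,\ddot q(s),\qquad
\partial_yh=y\,\big(K_2+K_1\,\ddot q(s)\big).
\]
\item[ii)] If $\bx'\ne X(t)$, then
\[
|K_0[X](t,\bx')-K_0[Y](t,\bx)|\le C\Big(\frac{|\bx-\bx'|+b}{r}+|\bx-\bx'|+d\Big).
\]
\item[iii)] Let $X$ be a perturbation of $Y$. The following differences, taken at
$(t,\bx)$, vanish for $r>2T$, and for $r\ge2b$ they satisfy
\begin{align*}
|K_k[X]-K_k[Y]|&\le Cr^{-k}\,(b/r+d),\\
|K_k[X]\ddot X(s_X)-K_k[Y]\ddot Y(s_Y)|&\le Cr^{-k}\,\big(d/r+a(s_X)\big).
\end{align*}
\item[iv)] If $X$ is a perturbation of $Y$ and $t'\mapsto\bx(t')$ is
$\bar v$--Lipschitz, then
\[
\int_0^ta\big(s_X(t',\bx(t'))\big)^2\ud t'\le C\int_0^ta(s)^2\ud s .
\]
\end{itemize}
\end{lemma}

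\begin{proof}
i) The first claim follows from $|Y(t)-Y(s)|\le\bar v\tau$. By the implicit function
theorem $s$ is $C^1$ away from the world line, with
$\nabla_{t,\bx}s=(1,-n)/(1-n\cdot\dot q(s))$. Hence the derivatives of $s$ and
$\tau$ are of type $K_0$, those of $n$ are of type $K_1$, and the first formula is
the chain rule. For fixed $(t,x)$, the function $h$ depends on $y$ only through
$s$, since $n'=(x-q(s))/(t-s)$. As $\partial_ys=yK_1$, the second formula follows.
Note that $\partial_ys\ne0$ for $y>0$, and that $\nabla_xs$ vanishes at one point
$x$ at most. So the formulas hold for almost every $y$ when $(t,x)$ is fixed, and
for almost every $x$ when $(t,y)$ is fixed.

ii) Let $\mathbf r_X=\bx'-X(s_X)$ and $\mathbf r_Y=\bx-Y(s_Y)$. We have
$|s_X-s_Y|\le|\mathbf r_X-\mathbf r_Y|$, and therefore
\begin{equation}\label{ds}
(1-\bar v)\,|\mathbf r_X-\mathbf r_Y|\le|\bx-\bx'|+\min_{s\in\{s_X,s_Y\}}|X(s)-Y(s)| .
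\end{equation}
Since $|X(s_Y)-Y(s_Y)|\le b+d\,\tau_Y$ and
$|n_X-n_Y|\le2|\mathbf r_X-\mathbf r_Y|/\tau_Y$, the difference $n_X-n_Y$ obeys the
announced bound. Next,
$|\dot X(s_X)-\dot Y(s_Y)|\le d+|\dot Y(s_X)-\dot Y(s_Y)|$. The last term vanishes
if both times are negative. Otherwise the minimum in \eqref{ds} is at most $b$, and
this term is at most $C\bar a(|\bx-\bx'|+b)$.

iii) If $|\bx-Y(0)|\ge t$, then $s_X=s_Y\le0$ and the differences vanish. Otherwise
both times are positive and $r\le2T$. For $r\ge2b$, both $\tau_X$ and $\tau_Y$ are
comparable to $r$, and $|\tau_X-\tau_Y|\le Cb$ by \eqref{ds}. With ii) this gives
the first bound. We write the second difference as
\[
K_k[X]\,(\ddot X-\ddot Y)(s_X)+K_k[X]\big(\ddot Y(s_X)-\ddot Y(s_Y)\big)
+(K_k[X]-K_k[Y])\,\ddot Y(s_Y)
\]
and use $b\le d\le2Td/r$.

iv) Let $s_1,s_2$ be the retarded times associated with $t_1<t_2$. Then
$|(t_2-t_1)-(s_2-s_1)|\le\bar v(t_2-t_1)+\bar v|s_2-s_1|$, which forces
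$s_2-s_1\ge\frac{1-\bar v}{1+\bar v}(t_2-t_1)$. We change variables, recalling that
$s_X\le t'$ and that $a=0$ at negative times.
\end{proof}

\begin{lemma}[Estimates on the field]\label{l:field}
Let $R=|x-Y(t)|$. The following bounds hold for any admissible values.
\begin{itemize}
\item[a)] For every world line,
$|\cF[q](t,x)|\le C_0\kappa^2\sup_{s\le t}(1-|\dot q(s)|^2)^{-1/2}$, where $C_0$ is
an absolute constant.
\item[b)] For $R>0$,
\begin{align*}
|\cF[X](t,x')-\cF[Y](t,x)|&\le C\kappa^2(|x-x'|+d)(1+1/R),\\
|\cF[Y](t',x')-\cF[Y](t,x)|&\le C\kappa^2(|x-x'|+|t-t'|)(1+1/R).
\end{align*}
\item[c)] For $R\ge1/\kappa$, $\ |\cF[Y](t,x)|\le C(R^{-2}+\kappa^{1/2}R^{-1/2})$.
\item[d)] Let $X$ be a perturbation of $Y$ and $\cD=\cF[X]-\cF[Y]$. Then
\begin{align}
|\cD(t,x)|&\le C\kappa^2\min(1,d/R)&&\text{if }R>0,\label{D0}\\
|\nabla_x\cD(t,x)|&\le C\kappa^2\Big(\frac d{R^2}+\int a(s_X(t,x,y))\ud\nu(y)\Big)
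&&\text{a.e. on }\{R>2b\},\label{D1}
\end{align}
and, if $R\ge\max(2b,1/\kappa)$,
\begin{equation}\label{D2}
|\cD(t,x)|\le C\Big(\frac b{R^3}+\frac{\kappa^{1/2}d}{R^{3/2}}
+\frac{\kappa^{1/2}}{R}\int_0^{2T}a(s_X(t,x,y))\frac{\ud y}{\sqrt y}\Big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For $|n'|\le1$ we have $|n'-v|^2\le2(1-n'\cdot v)$, so that
\[
\frac{|n'-v|}{1-n'\cdot v}\le\Big(\frac2{1-|v|}\Big)^{1/2}\le\frac2{\sqrt{1-|v|^2}} .
\]
Since $v\times n'=v\times(n'-v)$, this proves a).

The first bound of b) follows from \eqref{field} and Lemma~\ref{l:ret}-ii), because
$r=(R^2+y^2)^{1/2}\ge R$. In the remaining case $x'=X(t)$ we have
$R\le|x-x'|+d$ and we use a). The second bound follows from a) if
$|x-x'|+|t-t'|\ge R/2$, and from $|\nabla_{t,x}h[Y]|\le C(1+1/r)$ otherwise.
As $\cD$ vanishes for $R>2T$, a) and b) imply \eqref{D0}. To get \eqref{D1} we
apply Lemma~\ref{l:ret}-iii) to $\nabla_xh=K_1+K_0\,\ddot q(s)$.

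For the other two bounds we integrate by parts in \eqref{field}:
\[
\cF[q]=-\frac1{4\pi}\int_0^\infty\kappa J_1(\kappa y)\,\frac{\partial_yh}{y}\ud y
=\int_0^\infty\kappa J_1(\kappa y)\big(K_2+K_1\ddot q(s)\big)\ud y .
\]
We integrate by parts once more in the term without acceleration:
\[
\cF[q]=K_2\big|_{y=0}+\int_0^\infty J_0(\kappa y)K_3\ud y
+\int_0^\infty\big(J_0(\kappa y)K_2+\kappa J_1(\kappa y)K_1\big)\ddot q(s)\ud y .
\]
For $R\ge1/\kappa$ we have $r^{-1}\le(Ry)^{-1/2}\le(\kappa/y)^{1/2}$, whence
\[
|J_0(\kappa y)|\,r^{-2}+\kappa|J_1(\kappa y)|\,r^{-1}\le C(\kappa/y)^{1/2}\,r^{-1}.
\]
Moreover $\int_0^\infty y^{-1/2}r^{-k}\ud y=CR^{1/2-k}$ for $k=1,2$. This gives c).
By Lemma~\ref{l:ret}-iii), the first two terms contribute at most
$C(bR^{-3}+dR^{-2})$ to $\cD$, and $R^{-2}\le\kappa^{1/2}R^{-3/2}$. The third
contributes at most $C\int_0^{2T}(\kappa/y)^{1/2}r^{-1}(d/r+a(s_X))\ud y$. This
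gives \eqref{D2}.
\end{proof}

\section{Existence of solutions and mean--field limit}\label{s:ex}

In this section $\kappa>0$ is fixed and the constants may depend on it. The force
between two charges is bounded, but discontinuous when they meet. We treat
collisions in the manner of Filippov.

\begin{defin}\label{def}
A solution of \eqref{part} is a Lipschitz family $(X_i,U_i)_{1\le i\le N}$ which
satisfies \eqref{part} for almost every $t\in[0,T]$. Here $h[X_j](t,X_i(t),0)$ is
$0$ if $j=i$, and takes some admissible value if $j\ne i$ and $X_i(t)=X_j(t)$. We
write $Z_i=(X_i,U_i,\alpha_i)$ and $\mu^N(t)=\frac1N\sum_i\delta_{Z_i(t)}$.
\end{defin}

\begin{theo}\label{t:part}
Assume \eqref{H1}. For any initial state, \eqref{part} has a solution on $[0,T]$.
Every solution satisfies
\begin{equation}\label{gam}
\max_i\gamma(U_i(t))\le e^{C(1+\kappa^2)t}\max_i\gamma(U_i(0)),
\end{equation}
with $C$ independent of $N$ and $\kappa$. The solution is unique up to the first
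collision.
\end{theo}

\begin{theo}\label{t:mf}
Assume \eqref{H1}--\eqref{H2}. Equation \eqref{kin} has a unique solution
$(f^\kappa,F^\kappa)$ such that $F^\kappa$ is bounded and Lipschitz on
$[0,T]\times\R^3$ and $f^\kappa$ is transported by its characteristic flow. For
each $M>0$ there is $C$, independent of $N$, such that every solution of
\eqref{part} with $\max_i|U_i(0)|\le M$ satisfies
\[
\sup_{0\le t\le T}W_1\big(\mu^N(t),f^\kappa(t)\big)\le C\,W_1\big(\mu^N(0),f_0\big).
\]
\end{theo}

\begin{rmk}
The energy of the BLTP field has no sign, and we never use it. Global existence
comes from Lemma~\ref{l:field}-a): the field of a charge grows at most linearly
with its Lorentz factor.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{t:part}]
Let $\Gamma(t)=\max_i\sup_{s\le t}\gamma(U_i(s))$. Lemma~\ref{l:field}-a) yields
$\Gamma(t)\le\Gamma(0)+C(1+\kappa^2)\int_0^t\Gamma$, hence \eqref{gam}.

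For $k\ge1$, define $(X^k_i,U^k_i)$ by $\dot X_i^k=v(U_i^k)$, with $\dot U_i^k=0$
for $t\le1/k$, and $\dot U^k_i(t)$ equal afterwards to the force of \eqref{part}
evaluated at time $t-1/k$. Since the field depends only on the past, this defines
the approximation step by step. It satisfies \eqref{gam}, so $\dot U^k_i$ is
bounded uniformly in $k$. Along a subsequence, $(X_i^k,U_i^k)$ converges uniformly
on $[0,T]$ to a Lipschitz limit, and the functions
$h^k_{ij}(t)=h[X^k_j](t,X^k_i(t),0)$ converge weakly--$\star$ in $L^\infty(0,T)$.

By Lemma~\ref{l:ret}-ii), $h[X_j^k](t,X^k_i(t),y)$ tends to $h[X_j](t,X_i(t),y)$,
unless $y=0$ and $X_i(t)=X_j(t)$. We have $h^k_{ii}=0$. If $j\ne i$ and
$X_i(t)=X_j(t)$, the retarded time tends to $t$, so the distance from $h_{ij}^k(t)$
to $\mathcal C(\dot X_j(t))$ tends to $0$. By convexity, the weak limit is
admissible for almost every such $t$. The delay $1/k$ does not affect weak limits,
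and we obtain a solution.

Finally, consider two solutions with the same data, on a compact time interval
where the first has no collision. Let $d(t)$ be their largest distance in phase
space up to time $t$. The mutual forces differ by at most $Cd(t)$, by
Lemma~\ref{l:field}-b). So do the self--forces, by Lemma~\ref{l:ret}-ii) with
$r=y$, since $\int_0^\infty|J_2(\kappa y)|y^{-1}(1+y^{-1})\ud y<\infty$.
Gr\"onwall's lemma gives $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mf}]
{\it Step 1. Existence and uniqueness.}
Let $\mathcal X$ be the set of continuous fields $G$ on $[0,T]\times\R^3$ which are
$M_2$--Lipschitz in $x$ and satisfy $|G(t,x)|\le M_1e^{\lambda t}$. It is complete
for the uniform norm. For $G\in\mathcal X$, let $f^G$ be the density transported by
the characteristics of $G$, and set
\[
\cT G=F_0+\cL_\kappa(f^G).
\]
On the support of $f^G(t)$ we have $\gamma\le C+CM_1e^{\lambda t}/\lambda$. By
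Lemma~\ref{l:field}-a), $|\cT G|\le M_1e^{\lambda t}$ for all sufficiently large
$M_1$ and $\lambda$. These two numbers fix $\bar v$ and $\bar a$. The flow
preserves the Lebesgue measure, so they also fix a bound on the spatial density
$\sum_\alpha\int f^G_\alpha\ud u$. Thus
\begin{equation}\label{coul}
\sup_{t,x}\int_{\mathcal Z}\Big(1+\frac1{|x-Y_z(t)|}\Big)f_0(z)\ud z\le C,
\end{equation}
independently of $M_2$. By Lemma~\ref{l:field}-b), $\cT G$ is Lipschitz in $(t,x)$
with a constant independent of $M_2$. Hence $\cT$ maps $\mathcal X$ into itself for
all large $M_2$.

The characteristics of $G_1,G_2\in\mathcal X$ differ at time $t$ by at most
$C\int_0^t\|(G_1-G_2)(s)\|_\infty\ud s$. By Lemma~\ref{l:field}-b) and
\eqref{coul}, the same bound holds for $\|(\cT G_1-\cT G_2)(t)\|_\infty$. So a power
of $\cT$ is a contraction. Any bounded Lipschitz field $G$ belongs to such a set
$\mathcal X$. The fixed point $F^\kappa$ is therefore unique in this class, and
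$\cT^kG\to F^\kappa$ uniformly for every such $G$.

{\it Step 2. Stability.}
Let $(Y_z,\bar U_z)$ be the characteristics of $F^\kappa$. An optimal coupling of
$\mu^N(0)$ and $f_0$ gives a probability measure $\pi$ on pairs $\omega=(i,z)$,
whose marginals are the uniform law and $f_0$. Let $d(t,\omega)$ be the supremum
over $[0,t]$ of the distance in $\mathcal Z$ between $Z_i$ and
$(Y_z,\bar U_z,\alpha)$. By \eqref{gam}, all speeds are bounded by some $\bar v<1$
independent of $N$. Lemma~\ref{l:field}-a),b) gives
\[
\Big|\frac{\mathrm d}{\mathrm dt}(U_i-\bar U_z)\Big|\le Cd(t,\omega)
+C\int\big(d(t,\omega)+d(t,\omega')\big)
\Big(1+\frac1{|Y_z(t)-Y_{z'}(t)|}\Big)\ud\pi(\omega').
\]
This includes self--forces and collisions. The singular weight involves only the
kinetic solution. We integrate with respect to $\pi$ and apply \eqref{coul} in each
of the two variables. We find that $\mathcal W(t)=\int d(t,\omega)\ud\pi$ satisfies
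$\mathcal W(t)\le\mathcal W(0)+C\int_0^t\mathcal W$, and the claim follows.
\end{proof}

\section{Small Bopp length asymptotics}\label{s:as}

\subsection{Dimensional analysis}

Consider $N$ particles with charges $Qe_\alpha$ and masses $Mm_\alpha$, in
Heaviside units, and let $\lambda_B$ be the length which enters the BLTP equations.
Take $L_*=NQ^2/(Mc^2)$ as unit of length, $L_*/c$ as unit of time and $NQ/L_*^2$ as
unit of field. This gives \eqref{part} with $\kappa=L_*/\lambda_B$.

Two small lengths are then present. Near a charge, the Coulomb singularity is
smoothed at distance $\kappa^{-1}$. But $G_\kappa$ depends on
$\kappa^2(t^2-|x|^2)$, so at distances of order one the light cone is smoothed only
over a width $\kappa^{-2}$. The condition $\kappa\ll N^{1/6}$ means that this width
exceeds the typical distance $N^{-1/3}$ between particles.

\subsection{Statements of the results}

We assume \eqref{H2} and
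\begin{equation}\tag{\bf H3}\label{H3}
\left\{\begin{array}{l}
(f,F)\text{ solves \eqref{vm} on $[0,T]$, $f(0)=f_0$, and $f$ has compact support,}\\
f_\alpha\in C([0,T];H^4(\R^6)),\qquad F\in C([0,T];H^4(\R^3)).
\end{array}\right.
\end{equation}
For smooth data, a regular solution exists as long as its momentum support stays
bounded \cite{GS}. For $\mu\in\{0,\kappa\}$, let $\cM_\mu(f)$ be the field of the
retarded potentials which solve $(\Box+\mu^2)(\phi,A)=(\rho,\bj)$. Thus
$\cL_\kappa=\cM_0-\cM_\kappa$. In \eqref{part} and \eqref{kin} we take
\[
F_0=F-\cM_0(f).
\]
This is a source--free Maxwell field, hence a source--free BLTP field. It is
determined by the initial data of \eqref{vm} and depends neither on $N$ nor on
$\kappa$. We check below that it satisfies \eqref{H1}. Let $\varphi^t$ and
$\varphi_\kappa^t$ be the characteristic flows of $F$ and $F^\kappa$.

\begin{theo}\label{t:kin}
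There exist $\kappa_0\ge1$ and $C$ such that, for $\kappa\ge\kappa_0$,
\[
\sup_{0\le t\le T}\big(\|f^\kappa-f\|_{H^3}+\|F^\kappa-F\|_{H^3}\big)\le\frac C\kappa,
\qquad\|F^\kappa\|_{W^{1,\infty}([0,T]\times\R^3)}\le C .
\]
\end{theo}

\begin{theo}\label{t:main}
Let $0<\delta<1/6$, $p>0$, and let $\mathcal B\subset\R^3$ be a ball. There exist
$C$ and $N_0$ with the following property. Let $N\ge N_0$ and
$\kappa_0\le\kappa\le N^\delta$, and let $z_1,\dots,z_N$ be independent with law
$f_0$. Outside an event of probability at most $N^{-p}$, every solution of
\eqref{part} with $Z_i(0)=z_i$ satisfies, for all $0\le t\le T$,
\begin{equation}\label{main1}
\max_i|Z_i(t)-\varphi_\kappa^t(z_i)|\le\frac{\kappa}{\sqrt N}\,e^{C\sqrt{\log N}},
\end{equation}
as well as
\begin{equation}\label{main2}
\max_i|Z_i(t)-\varphi^t(z_i)|\le\frac C\kappa,\qquad
\sup_{x\in\mathcal B}|F^N(t,x)-F(t,x)|\le\frac C{\sqrt\kappa}.
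\end{equation}
\end{theo}

\begin{rmk}
The points $\varphi^t(z_i)$ are independent with law $f(t)$, so \eqref{main2}
gives propagation of chaos towards \eqref{vm} as soon as $\kappa\to\infty$. Since
$\varphi^t$ is Lipschitz, it also gives
$W_1(\mu^N(t),f(t))\le C/\kappa+CW_1(\mu^N(0),f_0)$. The last term has expectation
$O(N^{-1/6})$, see \cite{FG}.
\end{rmk}

From now on, the constants do not depend on $\kappa$ or $N$.

\subsection{Convergence of the kinetic model}

\begin{proof}[Proof of Theorem~\ref{t:kin}]
{\it Step 1. Linear estimates.}
Let $\omega=(|\xi|^2+\mu^2)^{1/2}$. For $t\le0$ the potentials are superpositions
of boosted Coulomb or Yukawa potentials. Their Fourier transform in $x$ is
\[
\sum_\alpha e_\alpha\int\frac{(1,v)\,e^{-it\xi\cdot v}}{\omega^2-(\xi\cdot v)^2}\,
\widehat f_{0,\alpha}(\xi,u)\ud u,\qquad v=v(u).
\]
Hence $\omega|\widehat{\cM_\mu}|+|\partial_t\widehat{\cM_\mu}|
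\le C\sum_\alpha\int|\widehat f_{0,\alpha}|\ud u$ at $t=0$. Since $1/|\xi|$ is
locally square integrable, $\cM_0(f)(0)\in H^3$. So $F_0$ belongs to
$C([0,T];H^3)\cap C^1([0,T];H^2)$ and \eqref{H1} holds.

The field satisfies
$(\Box+\mu^2)\cM_\mu=\Sigma:=(-\nabla\rho-\partial_t\bj,\curl\bj)$, and $\bj$ is
continuous at $t=0$. The energy inequality gives, for $k\le3$,
\begin{equation}\label{kg}
\|\partial_t\cM_\mu(t)\|_{H^k}+\mu\|\cM_\mu(t)\|_{H^k}
\le C\|f_0\|_{H^k}+C\int_0^t\|\Sigma\|_{H^k}\ud s .
\end{equation}
Computing $\partial_t\bj$ from the Vlasov equation, we see from \eqref{H3} that the
source associated with $f$ is bounded in $H^3$. Therefore
\begin{equation}\label{proca}
\|\cM_\kappa(f)(t)\|_{H^3}\le C/\kappa .
\end{equation}
Next, let $g$ vanish for $t\le0$ and satisfy conservation of charge. Its potentials
obey the Lorenz condition, so that $\partial_tE-\curl B=\mu^2A-\bj$ and
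\[
\frac12\frac{\mathrm d}{\mathrm dt}\int\big(|E|^2+|B|^2+\mu^2\phi^2+\mu^2|A|^2\big)\ud x
=-\int\bj\cdot E\ud x .
\]
Applying this to the derivatives in $x$ as well, we get
\begin{equation}\label{poy}
\|\cM_\mu(g)(t)\|_{H^3}\le\int_0^t\|\bj\|_{H^3}\ud s .
\end{equation}

{\it Step 2. An invariant set.}
Let $G$ be a continuous field with $\sup_t\|G-F\|_{H^3}\le1$. It is bounded and
Lipschitz in $x$, and $g=f^G-f$ is supported in a fixed compact set. We have
$g(0)=0$ and
\[
\partial_tg_\alpha+v\cdot\nabla_xg_\alpha+\Lambda_\alpha G\cdot\nabla_ug_\alpha
=-\Lambda_\alpha(G-F)\cdot\nabla_uf_\alpha .
\]
Sobolev's inequalities in the variable $x\in\R^3$ give, for $k=2,3$ and
$|\beta|+|\beta'|\le k$,
\[
\|\partial^\beta\psi_1(x)\,\partial^{\beta'}\psi_2(x,u)\|_{L^2(\R^6)}
\le C\|\psi_1\|_{H^k(\R^3)}\|\psi_2\|_{H^k(\R^6)} .
\]
In the $H^3$ energy estimate for $g$, the case $k=2$ controls the commutators and
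the case $k=3$ controls the right hand side. We obtain
$\|g(t)\|_{H^3}\le C\int_0^t\|G-F\|_{H^3}\ud s$. Now
$\cT G-F=\cM_0(g)-\cM_\kappa(g)-\cM_\kappa(f)$, so \eqref{proca} and \eqref{poy}
yield
\[
\|(\cT G-F)(t)\|_{H^3}\le\frac{C_1}\kappa+C_2\int_0^t\|G-F\|_{H^3}\ud s .
\]
For $\kappa\ge\kappa_0=1+2C_1e^{2C_2T}$, the bound
$\|(G-F)(t)\|_{H^3}\le2C_1e^{2C_2t}/\kappa$ is thus preserved by $\cT$. It holds
for all the iterates $\cT^kF$, hence for their uniform limit $F^\kappa$. The bound
on $f^\kappa-f$ follows.

Finally, the source $\Sigma$ associated with $f^\kappa$ is bounded in $H^2$. By
\eqref{kg}, $\partial_tF^\kappa$ is bounded in $H^2\subset L^\infty$.
\end{proof}

\subsection{Convergence of the particles to the Vlasov--Maxwell system}

Let $(Y_j,\bar U_j)$ be the characteristic of $F^\kappa$ issued from $z_j$. By
Theorem~\ref{t:kin}, the momenta $\bar U_j$ are bounded, $\ddot Y_j$ is bounded and
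Lipschitz on $(0,T]$, and the law of $Y_j(t)$ has a bounded density. All these
bounds are uniform in $\kappa\ge\kappa_0$. We enlarge $\mathcal B$ so that it
contains all points within distance $T+1$ of the spatial support of $f_0$. We set
\[
L=\log N,\qquad r_N=(L/N)^{1/3},\qquad\varepsilon=(\kappa L/N)^{1/2},\qquad
\|c\|^2=\frac1N\sum_{j=1}^N|c_j|^2 .
\]
For large $N$ we have $\kappa^2r_N^3\le\varepsilon$.

\begin{lemma}[Typical configurations]\label{l:typ}
For large $N$, outside an event of probability at most $N^{-p}$, we have for all
$0\le t\le T$
\begin{align}
&\frac1N\#\{j:|x-Y_j(t)|\le r\}\le Cr^3&&\text{for }x\in\R^3,\ r\ge r_N,\label{count}\\
&\Big|\frac1N\sum_je_{\alpha_j}\cF[Y_j](t,x)-\cL_\kappa(f^\kappa)(t,x)\Big|\le C\varepsilon
&&\text{for }x\in\mathcal B.\label{lln}
\end{align}
On the same event, with $R_j=|x-Y_j(t)|$ and for all $x\in\R^3$, $r\ge r_N$,
\begin{equation}\label{sums}
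\frac1N\sum_{r_N<R_j\le r}\frac1{R_j}\le Cr^2,\qquad
\frac1N\sum_{R_j>r_N}\frac1{R_j^2}\le C,\qquad
\frac1N\sum_{R_j>r_N}\frac1{R_j^3}\le CL .
\end{equation}
\end{lemma}

\begin{proof}
The number of points $Y_j(t)$ in a given ball of radius $3r_N$ is binomial, with
mean at most $CL$. By Chernoff's bound it exceeds $C'L$ with probability at most
$N^{-p-2}$, if $C'$ is large. We take a union bound over an $r_N$--net of
$[0,T]\times\mathcal B$, which has $O(N^{4/3})$ points. Since $|\dot Y_j|<1$, this
gives \eqref{count} for $r=r_N$, and then for $r\ge r_N$ by covering. Summation
over dyadic shells gives \eqref{sums}.

For fixed $(t,x)$ the variables $e_{\alpha_j}\cF[Y_j](t,x)$ are independent, with
mean \eqref{Lop}, and they are bounded by $C\kappa^2$. By
Lemma~\ref{l:field}-a),c), their second moment is at most
\[
C\,\mathbb E\Big[\kappa^4\mathbf 1_{R_j<1/\kappa}
+\big(R_j^{-4}+\kappa R_j^{-1}\big)\mathbf 1_{R_j\ge1/\kappa}\Big]\le C\kappa .
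\]
Bernstein's inequality shows that the deviation in \eqref{lln} exceeds
$C'(\varepsilon+\kappa^2L/N)$ with probability at most $N^{-p-5}$, if $C'$ is
large. So \eqref{lln} holds on an $r_N^3$--net of $[0,T]\times\mathcal B$, which
has $O(N^4)$ points. To pass to an arbitrary point, we use
Lemma~\ref{l:field}-a) for the indices with $R_j\le r_N$, and
Lemma~\ref{l:field}-b) for the others. By \eqref{count}, \eqref{sums} and the
Lipschitz bound on $F^\kappa-F_0$, the error is at most $C\kappa^2r_N^3$.
\end{proof}

From now on the configuration is typical, and the argument is deterministic. We set
\[
\ell=c_0\kappa^{-2},
\]
where $0<c_0\le1/2$ will be chosen below. Until then the constants do not depend on
$c_0$. Since $\delta<1/6$, we have $\ell\ge r_N$ for large $N$.

Take any solution of \eqref{part} with $Z_i(0)=z_i$. Let $T_*\le T$ be the largest
time such that
\begin{equation}\label{boot}
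|X_j-Y_j|\le\ell,\qquad|U_j-\bar U_j|\le1\qquad\text{on }[0,T_*],\text{ for all }j .
\end{equation}
On this interval $X_j$ is a perturbation of $Y_j$, with uniform $\bar v$ and
$\bar a$. We put
\[
d_j(t)=\sup_{[0,t]}\big(|X_j-Y_j|+|U_j-\bar U_j|\big),\qquad
a_j=|\ddot X_j-\ddot Y_j|,\qquad
w_j=\Big|\frac{\mathrm d}{\mathrm dt}(U_j-\bar U_j)\Big|,
\]
and $\cE(t)=\big(\int_0^t\|w(s)\|^2\ud s\big)^{1/2}$. Since
$d_j(t)\le C\int_0^tw_j$ and $a_j\le w_j+Cd_j$, we have
\begin{equation}\label{dE}
\|d(t)\|+\Big(\int_0^t\|a(s)\|^2\ud s\Big)^{1/2}\le C\cE(t).
\end{equation}
Let $\cD_j=\cF[X_j]-\cF[Y_j]$ and $\cD=\frac1N\sum_je_{\alpha_j}\cD_j$. At the
point $X_i(t)$, the field $\cF[X_j]$ is given the value which occurs in
Definition~\ref{def}. By \eqref{lln} and the Lipschitz bound on $F^\kappa$,
\begin{equation}\label{wi}
w_i(t)\le C\big(d_i(t)+\varepsilon+|\cD(t,X_i(t))|\big).
\end{equation}

Let $\chi\ge0$ be smooth and even, supported in the unit ball, with integral $1$,
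and let $\chi_\ell=\ell^{-3}\chi(\cdot/\ell)$. Suppose that $|x_j-Y_j(s)|\le\ell$
for some $s\in[0,T]$ and all $j$. Then \eqref{count} gives
$\frac1N\sum_j\chi_\ell(\cdot-x_j)\le C$, and the Cauchy--Schwarz inequality yields
\begin{equation}\label{sieve}
\Big\|\frac1N\sum_jc_j\chi_\ell(\cdot-x_j)\Big\|_{L^2}\le C\|c\|,\qquad
\big\|\big((\chi_\ell*\Psi)(x_j)\big)_j\big\|\le C\|\Psi\|_{L^2}.
\end{equation}
The next statement shows that no power of $\kappa$ is lost above the scale $\ell$.

\begin{lemma}[Mean square estimate on the field]\label{l:L2}
For $0\le t\le T_*$ we have $\|\chi_\ell*\cD(t)\|_{L^2(\R^3)}\le C\cE(t)$.
\end{lemma}

\begin{proof}
Write $[\Phi(q)]_j=\Phi(X_j)-\Phi(Y_j)$. The field $\cD$ is the difference of the
fields, for $\mu=0$ and $\mu=\kappa$, of the potentials with Fourier transform
\[
\int_0^t\frac{\sin\omega(t-s)}\omega\,\frac1N\sum_je_{\alpha_j}
\big[(1,\dot q)e^{-i\xi\cdot q}\big]_j(s)\ud s,\qquad\omega=(|\xi|^2+\mu^2)^{1/2}.
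\]
Since $|\xi|\le\omega$, each component of $\widehat\cD(t,\xi)$ is a finite
combination, with coefficients bounded by $1$, of the integrals
\[
I=\frac1N\sum_je_{\alpha_j}\int_0^te^{\pm i\omega(t-s)}
\big[P(\dot q)e^{-i\xi\cdot q}\big]_j\ud s,\qquad P(v)\in\{1,v_1,v_2,v_3\}.
\]
The phase is not stationary. Setting $\psi(v)=P(v)/(1\pm v\cdot\xi/\omega)$ and
integrating by parts, we find
\[
\mp i\omega I=\frac1N\sum_je_{\alpha_j}\Big(\big[\psi(\dot q)e^{-i\xi\cdot q}\big]_j(t)
-\int_0^te^{\pm i\omega(t-s)}
\big[\ddot q\cdot\nabla\psi(\dot q)\,e^{-i\xi\cdot q}\big]_j\ud s\Big).
\]
There is no contribution from $s=0$, where the two trajectories have the same
position and velocity. The last bracket equals
\[
(\ddot X_j-\ddot Y_j)\cdot\nabla\psi(\dot X_j)e^{-i\xi\cdot X_j}
+\ddot Y_j\cdot\big[\nabla\psi(\dot q)e^{-i\xi\cdot q}\big]_j .
\]
We write the remaining brackets as integrals of derivatives along
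$Y_j+\theta(X_j-Y_j)$, $0\le\theta\le1$. Each such derivative produces at most one
factor $\xi$. Thus $I$ is a finite sum of integrals, in $\theta$ and possibly in
$s$, of expressions
\[
S(\xi)=\sigma(\xi)\,\frac1N\sum_jc_j\,\partial^\beta\psi(v_j)\,e^{-i\xi\cdot x_j}.
\]
Here $|\beta|\le2$, $|\sigma|\le1+1/|\xi|$, $|v_j|\le\bar v$ and
$|x_j-Y_j(s)|\le\ell$, with $s=t$ for the boundary term. The coefficients do not
depend on $\xi$. They satisfy $|c_j|\le Cd_j(t)$ or, under the time integral,
$|c_j|\le Ca_j(s)$. By \eqref{dE}, it is enough to prove that
$\|\widehat{\chi_\ell}\,S\|_{L^2}\le C\|c\|$.

For $|\xi|\le1$ we have $|S|\le C\|c\|/|\xi|$, which is square integrable. For
$|\xi|>1$ we separate the variables. The function $\partial^\beta\psi$ is a smooth
function of $(\vartheta,v)=(\xi/\omega,v)$ near the compact set
$\{|\vartheta|\le1,\ |v|\le\bar v\}$. We extend it to a smooth periodic function,
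and expand it as $\sum_{k,k'\in\mathbb Z^3}\gamma_{kk'}e^{ik\cdot\vartheta}e^{ik'\cdot v}$
with $\sum|\gamma_{kk'}|\le C$. For each term, Plancherel's theorem and
\eqref{sieve}, applied to the coefficients $c_je^{ik'\cdot v_j}$, give the bound
$C|\gamma_{kk'}|\,\|c\|$. Summing these bounds ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We work on $[0,T_*]$ and write $R_{ij}=|X_i(t)-Y_j(t)|$.
\smallskip

{\it Step 1. The deviation in mean square.}
Let $\widetilde\chi=\chi_\ell*\chi_\ell$, which is supported in the ball of radius
$2\ell$. We split
\[
\cD(t,X_i)=\mathrm I_i+\mathrm{II}_i+\mathrm{III}_i,\qquad
\mathrm I_i=(\widetilde\chi*\cD)(t,X_i).
\]
The terms $\mathrm{II}_i$ and $\mathrm{III}_i$ collect the quantities
$\frac1Ne_{\alpha_j}(\cD_j-\widetilde\chi*\cD_j)(t,X_i)$ with $R_{ij}\le4\ell$ and
$R_{ij}>4\ell$, respectively. By \eqref{sieve} and Lemma~\ref{l:L2},
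\[
\|\mathrm I(t)\|\le C\cE(t).
\]

For $\mathrm{II}_i$ we use Lemma~\ref{l:field}-a) when $R_{ij}\le r_N$. Otherwise
we use \eqref{D0}, together with
$\widetilde\chi*|\cdot|^{-1}\le C/\ell\le C/R_{ij}$. With \eqref{count},
\eqref{sums} and the Cauchy--Schwarz inequality, this gives
\[
|\mathrm{II}_i|\le C\kappa^2r_N^3+\frac{C\kappa^2}N\sum_{r_N<R_{ij}\le4\ell}\frac{d_j}{R_{ij}}
\le C\varepsilon+C\kappa^2\Big(\frac1N\sum_{R_{ij}\le4\ell}d_j^2\Big)^{1/2}.
\]
The condition $R_{ij}\le4\ell$ implies $|Y_i-Y_j|\le5\ell$. For a given $j$ it
therefore holds for at most $CN\ell^3$ indices $i$. Since $\kappa^2\ell^{3/2}\le1$,
\[
\|\mathrm{II}(t)\|\le C\varepsilon+C\kappa^2\ell^{3/2}\|d(t)\|\le C\varepsilon+C\cE(t).
\]

If $R_{ij}>4\ell$, the ball of center $X_i$ and radius $2\ell$ lies at distance at
least $R_{ij}/2>2\ell$ from $Y_j$, so \eqref{D1} holds in it. Moreover
$3\ell<|Y_i-Y_j|\le2R_{ij}$. Integrating \eqref{D1} along segments, we obtain
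\[
|\mathrm{III}_i|\le\frac{C\kappa^2\ell}N\sum_{|Y_i-Y_j|>3\ell}\frac{d_j}{|Y_i-Y_j|^2}
+\frac{C\kappa^2\ell}N\sum_j\mathcal A_{ij}(t),
\]
where
\[
\mathcal A_{ij}(t)=\int_0^1\!\!\iint
a_j\big(s_{X_j}(t,X_i(t)+\theta x,y)\big)\,\widetilde\chi(x)\ud x\ud\nu(y)\ud\theta .
\]
By \eqref{sums} and Schur's test, the first sum has norm at most $Cc_0\|d(t)\|$.
By Minkowski's inequality and Lemma~\ref{l:ret}-iv),
$\|\mathcal A_{ij}\|_{L^2(0,t)}\le C\|a_j\|_{L^2(0,t)}$. With \eqref{dE}, it
follows that
\[
\int_0^t\|\mathrm{III}(s)\|^2\ud s\le Cc_0^2\,\cE(t)^2 .
\]

We insert the three bounds in \eqref{wi}:
\[
\cE(t)^2\le C\varepsilon^2+C\int_0^t\cE(s)^2\ud s+Cc_0^2\,\cE(t)^2 .
\]
The quantity $\cE$ is finite, since the solution is Lipschitz. We now fix $c_0$ so
that $Cc_0^2\le1/2$. Gr\"onwall's lemma gives
\begin{equation}\label{ms}
\cE(T_*)\le C\varepsilon .
\end{equation}

{\it Step 2. The largest deviation.}
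Set
\[
b(t)=\max_j\sup_{[0,t]}|X_j-Y_j|,\qquad\eta(t)=\max_j\sup_{[0,t]}|U_j-\bar U_j| .
\]
Note that $1/\kappa\ge2\ell\ge2b$. By Lemma~\ref{l:field}-a), \eqref{D0},
\eqref{count} and the first bound of \eqref{sums}, the indices with
$R_{ij}\le1/\kappa$ contribute to $|\cD(t,X_i)|$ at most
\[
C\kappa^2\big(r_N^3+\kappa^{-2}(b+\eta)\big)\le C(\varepsilon+b+\eta).
\]
To the other indices we apply \eqref{D2}. By \eqref{sums} and the Cauchy--Schwarz
inequality, they contribute at most
\[
CL\,b+C(\kappa L)^{1/2}\|d\|+C\kappa^{1/2}\int_0^{2T}
\Big(\frac1N\sum_ja_j\big(s_{X_j}(t,X_i(t),y)\big)^2\Big)^{1/2}\frac{\ud y}{\sqrt y}.
\]
The two terms which carry a power of $\kappa$ have been estimated in Step~1. By
Lemma~\ref{l:ret}-iv), \eqref{dE} and \eqref{ms}, their integral over $[0,T_*]$ is
at most $C(\kappa L)^{1/2}\varepsilon=C\kappa L/\sqrt N$, for each $i$. So
\eqref{wi} yields
\[
b(t)\le\int_0^t\eta\ud s,\qquad
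\eta(t)\le C\int_0^t(Lb+\eta)\ud s+\frac{C\kappa L}{\sqrt N}.
\]
The function $\Theta=\sqrt L\,b+\eta$ therefore satisfies
$\Theta(t)\le C\sqrt L\int_0^t\Theta+C\kappa L/\sqrt N$, and
\[
\Theta(T_*)\le\frac\kappa{\sqrt N}\,e^{C\sqrt L}
\le\kappa^{-2}\,N^{3\delta-1/2}e^{C\sqrt L}.
\]
Since $\delta<1/6$, this is smaller than $\ell/2$ for large $N$. Both inequalities
of \eqref{boot} are then strict at time $T_*$. Hence $T_*=T$ and \eqref{main1}
holds.
\smallskip

{\it Step 3. Conclusion.}
Theorem~\ref{t:kin} gives $\|F^\kappa-F\|_\infty\le C/\kappa$, and therefore
$|\varphi_\kappa^t-\varphi^t|\le C/\kappa$. With $\Theta(T)\le\kappa^{-2}$, this
proves the first half of \eqref{main2}. For any $x$, Lemma~\ref{l:field}-a),
\eqref{D0}, \eqref{sums} and \eqref{ms} give
\[
|\cD(t,x)|\le C\kappa^2\big(r_N^3+\|d(t)\|\big)\le C\kappa^2\varepsilon .
\]
With \eqref{lln}, we get $|F^N-F|\le C/\kappa+C\kappa^2\varepsilon$ on
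$[0,T]\times\mathcal B$. Finally
$\kappa^2\varepsilon=\kappa^{-1/2}\kappa^3(L/N)^{1/2}\le\kappa^{-1/2}$ for large
$N$, which proves the second half.
\end{proof}

\end{document}
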